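\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Sz}{{\rm Sz}}
\newcommand{\Dz}{{\rm Dz}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{\LARGE Metric characterizations of separability of the bidual and of Szlenk indices in terms of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We show that a separable Banach space has
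a nonseparable bidual if and only if it admits a bilipschitz
embedding of one explicit countable weighted tree. In this case it
admits bilipschitz embeddings of all separable $\mathbb{R}$-trees.
It follows that asymptotic cones of non-elementary word hyperbolic
groups do not embed into reflexive spaces. We also show that the
Baudier--Kalton--Lancien characterization in terms of the countably
branching tree holds for all separable Banach spaces, without the
assumption of reflexivity. We obtain a similar characterization for
every countable ordinal $\alpha$ satisfying $\omega^\alpha=\alpha$.
\medskip

{\small \noindent{\bf Keywords:} asymptotic cone; bidual;
bi-Lipschitz embedding; countably branching tree; $\mathbb{R}$-tree;
Szlenk index; test-space}

\section{Introduction}

Trees gave the first example of a linear property of Banach spaces
that can be recognized from bilipschitz embeddings. The following
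result is due to Bourgain for the family of finite binary trees, and
to Baudier for the infinite one.

\begin{theorem}[\cite{Bou86,Bau07}]\label{T:BB}
The infinite binary tree admits a bilipschitz embedding into a
Banach space $X$ if and only if $X$ is not superreflexive.
\end{theorem}

Ostrovskii \cite{Ost14a} proved that the binary tree can be replaced
here by any non-elementary word hyperbolic group, that is, one which
is neither finite nor virtually cyclic. We use his terminology.

\begin{definition}
A metric space $M$ is a {\it test-space} for a class $\mathcal{P}$
of Banach spaces if the spaces admitting a bilipschitz embedding of
$M$ are exactly the spaces which are not in $\mathcal{P}$.
\end{definition}

Superreflexivity depends only on finite-dimensional subspaces. Much
less is known about test-spaces for properties which are not of this
kind. The interest in them goes back to Johnson's problem of
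characterizing reflexivity and the Radon--Nikod\'ym property in
metric terms, see \cite{Ost14b}. For reflexivity, Ostrovskii
\cite{Ost14b} found a characterization in which the bilipschitz
condition is imposed only on marked pairs of points, and Motakis and
Schlumprecht \cite{MS17} found one which uses two different metrics.
Ostrovskii \cite{Ost14b} also showed that the infinite diamond
detects the Radon--Nikod\'ym property among dual spaces. For recent
results on diamonds of ordinal height see \cite{BLP26}, and for a
general account see \cite{BL26}.

In this paper we determine what is detected by trees which are not
locally finite. All Banach spaces are real, and $B_X$ denotes the
closed unit ball of $X$.

\subsection{Weighted trees and separability of the bidual}

Let $\cT$ be the rooted weighted tree in which every vertex is
joined, for each positive rational $\ell$, to countably infinitely
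many children by edges of length $\ell$. We regard $\cT$ as the
countable set of its vertices with the shortest path distance. An
{\it $\mathbb{R}$-tree} is a metric space in which any two points
are joined by a unique arc, and this arc is isometric to an
interval.

\begin{theorem}\label{T:Bidual}
The following conditions on a Banach space $X$ are equivalent.
\begin{itemize}
\item[{\bf (1)}] $X$ has a separable subspace whose bidual is
nonseparable.
\item[{\bf (2)}] All separable $\mathbb{R}$-trees admit bilipschitz
embeddings into $X$ with uniformly bounded distortions.
\item[{\bf (3)}] $\cT$ admits a bilipschitz embedding into $X$.
\end{itemize}
In particular, a separable space $X$ admits a bilipschitz embedding
of $\cT$ if and only if $X^{**}$ is nonseparable.
\end{theorem}

Thus $\cT$ is a test-space for the class of spaces all of whose
separable subspaces have separable biduals. This class contains all
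reflexive spaces. As far as we know, no test-space for it was known
before.

A word hyperbolic group embeds into every nonsuperreflexive space
\cite{Ost14a}, and therefore into many reflexive spaces. The next
corollary shows that its asymptotic cones behave differently.

\begin{corollary}\label{C:Cones}
{\rm (a)} Let $G$ be a non-elementary word hyperbolic group. A
Banach space $X$ admits bilipschitz embeddings of all separable
subsets of an asymptotic cone of $G$ if and only if $X$ has a
separable subspace with nonseparable bidual.\medskip

{\rm (b)} No asymptotic cone of a finitely generated nonamenable
group admits a bilipschitz embedding into a reflexive Banach space.
\end{corollary}

We prove Theorem \ref{T:Bidual} in Section \ref{S:Weighted} and
Corollary \ref{C:Cones} in Section \ref{S:Appl}.

\subsection{Countably branching trees and Szlenk indices}

Let $Y$ be a Banach space, $K\subset Y^*$ be weak$^*$ compact, and
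$\ep>0$. The set $s_\ep(K)$ is obtained from $K$ by removing all
relatively weak$^*$ open subsets of diameter at most $\ep$.
Iterating, and taking intersections at limit ordinals, we get the
sets $s^\beta_\ep(K)$. Let $\Sz(Y,\ep)$ be the least $\beta$ with
$s_\ep^\beta(B_{Y^*})=\emptyset$, or $\infty$ if there is no such
$\beta$. The {\it Szlenk index} of $Y$ is
$\Sz(Y)=\sup_{\ep>0}\Sz(Y,\ep)$. The condition $\Sz(Y)\le\omega$
holds exactly when $Y$ has an equivalent asymptotically uniformly
smooth norm.

Denote by $\cC_\infty$ the rooted tree in which every vertex has
countably infinitely many children and all edges have length $1$.
Let $\cC_h$ be the ball of radius $h$ around its root.

\begin{theorem}[\cite{BKL10}]\label{T:BKL}
Let $X$ be a separable Banach space.\medskip

{\rm (a)} If $\max\{\Sz(X),\Sz(X^*)\}>\omega$, then $\cC_\infty$
admits a bilipschitz embedding into $X$.\medskip

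{\rm (b)} If $X$ is reflexive, the converse is also true.
\end{theorem}

The natural remaining question is whether reflexivity is needed in
(b). The best result known to us is due to Perreau \cite{Per20}, who
extended (b) to quasi-reflexive spaces. This leaves out, for
instance, the $\ell_2$-sum of countably many copies of the James
space. We answer the question in full.

\begin{theorem}\label{T:Count}
The following conditions on a separable Banach space $X$ are
equivalent.
\begin{itemize}
\item[{\bf (1)}] $\max\{\Sz(X),\Sz(X^*)\}>\omega$.
\item[{\bf (2)}] $\cC_\infty$ admits a bilipschitz embedding into
$X$.
\item[{\bf (3)}] The trees $\{\cC_h\}_{h=1}^\infty$ admit
bilipschitz embeddings into $X$ with uniformly bounded distortions.
\end{itemize}
\end{theorem}

Theorems \ref{T:Count} and \ref{T:Bidual} are the two ends of a
transfinite scale. For a countable ordinal $\alpha$, let
$\cT_\alpha$ be the weighted tree whose vertices are the finite
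sequences
\[
x=\big((\ell_1,n_1,\beta_1),\dots,(\ell_k,n_k,\beta_k)\big),\qquad
\alpha>\beta_1>\dots>\beta_k,
\]
where $\ell_i$ are positive rationals and $n_i\in\mathbb{N}$. The
vertex $x$ is joined to its parent, obtained by deleting the last
term, by an edge of length $\ell_k$. We put $\rk(x)=\beta_k$, and
give the root (the empty sequence) rank $\alpha$. Each $\cT_\alpha$
is isometric to a subset of $\cT$.

\begin{theorem}\label{T:Ord}
Let $\alpha$ be a countable ordinal with $\omega^\alpha=\alpha$. A
separable Banach space $X$ admits a bilipschitz embedding of
$\cT_\alpha$ if and only if $\max\{\Sz(X),\Sz(X^*)\}>\alpha$.
\end{theorem}

For the same ordinals, Motakis and Schlumprecht
\cite[Corollary 1.2 and its context]{MS17} characterized this
condition by embeddings of metrics on Schreier families, under the
assumption that $X$ is reflexive. We do not know whether Theorem
\ref{T:Ord} has an analogue for every ordinal of the form
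$\omega^\gamma$.

In all three theorems the main work is the proof of
non-embeddability. In a nonreflexive space, the increments of an
embedding along the edges have limits only in $X^{**}$. The
difference between an increment and its limit is then weak$^*$ null,
and the smoothness of $X$ says nothing about it. We therefore follow
two branches simultaneously. If their limit increments are close in
norm, then the differences of their actual increments are close to
weakly small vectors of $X$. Smoothness of $X$ then keeps the images
of the branches close together, which a bilipschitz map cannot do.
Consequently, passing to a larger scale forces the limit increments
into a smaller convex subset of $X^{**}$. The Szlenk index of $X^*$
limits how many times this can happen.

This scheme combines two known ideas. Improvement from one scale to
the next is used for trees by Kloeckner \cite{Klo14} and by Baudier
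and Zhang \cite{BZ16}. Comparison of interlaced branches is used by
Kalton \cite{Kal07}, Lancien and Raja \cite{LR18}, and Perreau
\cite{Per20}.

We prove Theorem \ref{T:Count} in Section \ref{S:Count} and Theorem
\ref{T:Ord} in Section \ref{S:Weighted}.

\subsection{Stability under nonlinear maps}

A map $q:Y\to X$ is a {\it uniform quotient map} if it is uniformly
continuous and for each $r>0$ there is $s>0$ such that
$q(y+rB_Y)\supset q(y)+sB_X$ for all $y\in Y$. It is a {\it
Lipschitz quotient map} if it is Lipschitz and $s$ can be taken
proportional to $r$; see \cite{BJLPS99}. A map $g:X\to Y$ is a {\it
quasi-isometric} (or {\it coarse Lipschitz}) {\it embedding} if for
some $a\ge1$ and $b\ge0$ we have
$a^{-1}\|x-x'\|-b\le\|g(x)-g(x')\|\le a\|x-x'\|+b$ for all $x,x'$.

\begin{corollary}\label{C:Stab}
Let $X$ and $Y$ be separable Banach spaces.\medskip

{\rm (a)} Suppose that $\max\{\Sz(Y),\Sz(Y^*)\}\le\omega$. If $X$
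admits a quasi-isometric embedding into $Y$, or is a uniform
quotient of $Y$, then $\max\{\Sz(X),\Sz(X^*)\}\le\omega$.\medskip

{\rm (b)} If $Y^{**}$ is separable and $X$ is a Lipschitz quotient
of $Y$, then $X^{**}$ is separable.
\end{corollary}

For reflexive $Y$, part (a) is known: see \cite{BKL10} for
embeddings and \cite{DKR16} for quotients. We prove Corollary
\ref{C:Stab} in Section \ref{S:Appl}.

\subsection{Known results on the Szlenk index}

If $K\subset Y^*$ is weak$^*$ compact and convex, a {\it slice} of
$K$ is a set of the form $\{y^*\in K:y^*(y)>a\}$ with $y\in Y$. Let
$d_\ep(K)$ be the set obtained by removing from $K$ all slices of
diameter at most $\ep$. The indices $\Dz(Y,\ep)$ and $\Dz(Y)$ are
defined from $d_\ep$ in the same way as $\Sz(Y,\ep)$ and $\Sz(Y)$
are defined from $s_\ep$. By compactness, neither $\Sz(Y,\ep)$ nor
$\Dz(Y,\ep)$ can be a limit ordinal. We use the following facts
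about a separable Banach space $Y$.

\begin{itemize}
\item[{\bf (S1)}] If $Y^*$ is separable, then $\Sz(Y)$ is countable.
Otherwise $\Sz(Y)=\infty$. See \cite{Lan06}.

\item[{\bf (S2)}] If $\Sz(Y)\le\omega$, then $Y$ has an equivalent
norm whose dual ball $B$ has the following property: for each
$\ep>0$ there is $\delta>0$ with $s_\ep(B)\subset(1-\delta)B$. See
\cite{KOS99}.

\item[{\bf (S3)}] If $\Sz(Y)\le\omega^\gamma$ for an infinite
countable ordinal $\gamma$, then $\Dz(Y)\le\omega^\gamma$. See
\cite{HS14}.
\end{itemize}

\section{Embeddings of trees into spaces with large Szlenk
index}\label{S:Emb}

The construction in this section is a version of those in
\cite{BKL10,MS17}. The biorthogonal systems which it uses are of the
kind introduced by Stegall \cite{Ste75}.

Let $\Sigma$ be a countable rooted tree. We write $\sigma^-$ for the
parent of a non-root vertex $\sigma$, and $\sigma\preceq\tau$ if
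$\sigma$ lies on the path from the root to $\tau$. An
$\mathbb{R}$-tree is {\it modeled on $\Sigma$} if it is obtained as
follows. We start with a point $o$, and for each non-root $\sigma$
we attach a segment $I_\sigma$ by one of its ends. It is attached at
$o$ if $\sigma^-$ is the root, and at some point of $I_{\sigma^-}$
otherwise.

Every separable $\mathbb{R}$-tree has a dense subtree of this form.
To see this, take a dense sequence $\{x_n\}$ and add the arcs
$[o,x_n]$ one at a time.

\begin{proposition}\label{P:Emb}
Let $X$ be a Banach space, let $Y$ be either $X$ or $X^*$, and let
$\ep>0$. Suppose that there are nonempty weak$^*$ compact sets
$K_\sigma\subset B_{Y^*}$, $\sigma\in\Sigma$, such that
$K_{\sigma^-}\subset s_\ep(K_\sigma)$ for each non-root $\sigma$.
Then every $\mathbb{R}$-tree modeled on $\Sigma$ embeds into $X$
with distortion at most $2800/\ep^2$.
\end{proposition}

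\begin{proof}
We may assume that $\Sigma$ has more than one vertex, and then
$\ep<2$. Let $\delta=\ep/10$ and $\eta=\delta^2/12$. We first find
vectors $v_\sigma\in B_X$, indexed by the non-root vertices, with
the following property.

\begin{itemize}
\item[$(*)$] For all non-root $\sigma\preceq\tau$ there is
$\psi\in2B_{X^*}$ such that $\psi(v_\rho)\ge\delta$ if
$\sigma\preceq\rho\preceq\tau$, and $|\psi(v_\rho)|\le\eta$ if
$\sigma\not\preceq\rho$.
\end{itemize}

We need an observation. Let $G\subset Y^*$ be a finite-dimensional
subspace. Then every $e\in Y^*$ with $\ep/2<\|e\|\le2$ which lies in
a sufficiently small weak$^*$ neighborhood of $0$ satisfies
$\dist(e,G)>\ep/5$. Indeed, otherwise we find a weak$^*$ null net of
such functionals $e_i$ and elements $g_i\in G$ with
$\|e_i-g_i\|\le\ep/5$. Along a subnet, $g_i$ converges in norm to
some $g$, and $\|g\|\le\ep/5$ by weak$^*$ lower semicontinuity of
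the norm. Hence $\limsup\|e_i\|\le2\ep/5$, a contradiction.

List the non-root vertices as $\sigma_1,\sigma_2,\dots$, with
parents preceding their children. Pick any functional
$y^*_\emptyset$ in the set corresponding to the root. We choose
$y^*_\sigma\in K_\sigma$, $y_\sigma\in B_Y$ and $v_\sigma\in B_X$ by
induction. For $\sigma=\sigma_n$, let $G$ be the span of all
functionals $y^*_\rho$ chosen so far. If $Y=X^*$, we also include in
$G$ all vectors $v_\rho\in X\subset Y^*$ chosen so far.

Since $y^*_{\sigma^-}\in s_\ep(K_\sigma)$, every weak$^*$
neighborhood of $y^*_{\sigma^-}$ contains a point of $K_\sigma$ at
distance more than $\ep/2$ from it. So we can choose
$y^*_\sigma\in K_\sigma$ such that
$e_\sigma=y_\sigma^*-y^*_{\sigma^-}$ satisfies
\[
\dist(e_\sigma,G)>2\delta,\qquad |e_\sigma(y_\rho)|\le2^{-n-1}\eta
\quad\hbox{for all earlier }\rho.
\]
By the first inequality there is $y_\sigma\in B_Y$ which is
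annihilated by $G$ and satisfies $e_\sigma(y_\sigma)>2\delta$. If
$Y=X$, we let $v_\sigma=y_\sigma$. If $Y=X^*$, we use the Goldstine
theorem to choose $v_\sigma\in B_X$ such that
$|y_\rho(v_\sigma)-y_\sigma^*(y_\rho)|\le\eta/2$ for
$\rho=\sigma_1,\dots,\sigma_n$.

For every non-root $\rho$ we get
\begin{equation}\label{E:Biorth}
y^*_\emptyset(y_\rho)=0,\qquad e_\rho(y_\rho)>2\delta,\qquad
\sum_{\pi\ne\rho}|e_\pi(y_\rho)|\le\eta/2.
\end{equation}
If $Y=X$, then \eqref{E:Biorth} gives $(*)$ with
$\psi=y_\tau^*-y^*_{\sigma^-}=\sum_{\sigma\preceq\pi\preceq\tau}e_\pi$.

If $Y=X^*$, we take $\psi=y_\sigma$. When $\rho$ is earlier than
$\sigma$ in the list, $\psi(v_\rho)=0$. Otherwise $\psi(v_\rho)$ is
within $\eta/2$ of
$y_\rho^*(y_\sigma)=\sum_{\pi\preceq\rho}e_\pi(y_\sigma)$, and $(*)$
again follows from \eqref{E:Biorth}.
\medskip

Now consider an $\mathbb{R}$-tree modeled on $\Sigma$. Let
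$\lambda_\rho(x)$ be the length of $[o,x]\cap I_\rho$, and define
\[
f(x)=\sum_\rho\lambda_\rho(x)v_\rho.
\]
The sum is finite, and $f$ is $1$-Lipschitz. Let $x\in I_\tau$ and
$x'\in I_{\tau'}$, and let $\pi$ be the last common ancestor of
$\tau$ and $\tau'$. Then
\[
f(x)-f(x')=\pm tv_\pi+\sum_{\pi\prec\rho\preceq\tau}\lambda_\rho(x)v_\rho
-\sum_{\pi\prec\rho\preceq\tau'}\lambda_\rho(x')v_\rho,
\]
where $t\ge0$, and the first term is absent if $\pi$ is the root.
Denote by $L$ and $L'$ the sums of the coefficients in the two sums.
Then $d:=d(x,x')=t+L+L'$. Put $N=\|f(x)-f(x')\|$.

If $L>0$, we apply $(*)$ to $\tau$ and the child $\sigma$ of $\pi$
with $\sigma\preceq\tau$, and get $2N\ge\delta L-\eta d$. The same
estimate holds for $L'$. Property $(*)$ also gives
$\|v_\pi\|\ge\delta/2$, so that $N\ge\delta t/2-L-L'$. Therefore
\[
d\le\frac{2N}{\delta}+\frac3\delta(L+L')
\le\frac{14N}{\delta^2}+\frac{6\eta d}{\delta^2}
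=\frac{14N}{\delta^2}+\frac d2.
\]
Thus $d\le28N/\delta^2$, as required.
\end{proof}

\section{Averages of weakly small vectors}\label{S:Game}

Here we put the smoothness of $X$ into the form in which we use it.
Lemma \ref{L:Game} is a variant of the known descriptions of the
Szlenk index by convex combinations in weakly null trees, see
\cite{AJO05,Cau15}. We include a proof.

Consider the following {\it game with clock $\gamma$}, where
$\gamma$ is an ordinal. In move $i$ the first player names a
rational weight $\lambda_i>0$, an ordinal $\gamma_i<\gamma_{i-1}$
(where $\gamma_0=\gamma$), and a convex weak neighborhood $V_i$ of
$0$ in $X$. The second player answers with a vector
$u_i\in V_i\cap B_X$. The first player is required to reach
$\sum\lambda_i=1$, at which point the play ends. Its {\it outcome}
is the vector $\sum\lambda_iu_i$.

\begin{lemma}\label{L:Game}
Suppose that $\Sz(X,\ep)=\beta<\infty$. In the game with clock
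$\omega^\beta$, the first player can force the outcome to have norm
at most $2\ep$. If $\beta$ is finite, then for arbitrarily large
integers $m$ this can be done in exactly $m$ moves, all of weight
$1/m$.
\end{lemma}

\begin{proof}
We prove the following statement by induction on $\beta$. If
$K\subset B_{X^*}$ is weak$^*$ compact,
$s_\ep^\beta(K)=\emptyset$, and $\theta>\ep$, then in the game with
clock $\omega^\beta$ the first player can force the outcome $s$ to
satisfy $|x^*(s)|\le\theta$ for all $x^*\in K$. The lemma is the
case $K=B_{X^*}$, $\theta=2\ep$.

If $\beta=0$, then $K$ is empty and one move suffices. If $\beta$ is
a limit ordinal, then by compactness an earlier derived set is
already empty.

Let $\beta=\beta'+1$ and $K'=s_\ep^{\beta'}(K)$. Since
$s_\ep(K')=\emptyset$, the compact set $K'$ is covered by finitely
many sets of diameter at most $\ep$. So there is a finite set
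$A\subset X^*$ with $K'\subset A+\ep B_{X^*}$. Choose
$\ep<\theta''<\theta'<\theta$ and an integer $k$ with
$\theta'+1/k\le\theta$.

The first player plays $k$ rounds. Each round is a game with clock
$\omega^{\beta'}$, whose weights are then divided by $k$. Let
$s_1,\dots,s_k$ be the outcomes of the rounds. Throughout, the
neighborhoods are made so small that $|a(u)|\le\theta''-\ep$ for all
$a\in A$ and all answers $u$. Consequently $|x^*(s_j)|\le\theta''$
for all $x^*\in K'$ and all $j$. Before round $j$, put
\[
K_j=\{x^*\in K:\ |x^*(s_i)|\ge\theta'\hbox{ for some }i<j\}.
\]
This set is weak$^*$ compact and disjoint from $K'$, so
$s_\ep^{\beta'}(K_j)=\emptyset$. By the induction hypothesis, the
first player can force $|x^*(s_j)|\le\theta''$ for all
$x^*\in K_j$.

It follows that each $x^*\in K$ satisfies $|x^*(s_j)|\ge\theta'$ for
at most one $j$. Hence the outcome $s=\frac1k\sum s_j$ satisfies
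$|x^*(s)|\le\theta'+1/k\le\theta$. In round $j$ the first player
names $\omega^{\beta'}\cdot(k-j)+\xi$ whenever the strategy of that
round names $\xi$. These ordinals decrease and are smaller than
$\omega^\beta$.

If $\beta$ is finite, then the numbers of rounds at all levels of
the induction can be chosen depending only on $\beta$, $\theta$ and
$\ep$, and can be taken as large as we wish. This gives the last
assertion.
\end{proof}

The next lemma allows us to use increments along two branches as
answers in this game.

\begin{lemma}\label{L:Couple}
Let $w,w'\in B_{X^{**}}$, and let $V$ be a weak neighborhood of $0$
in $X$. There is a weak$^*$ neighborhood $N$ of $0$ in $X^{**}$ such
that any vectors $v\in B_X\cap(w+N)$ and $v'\in B_X\cap(w'+N)$
satisfy
\[
v-v'=z+4u\quad\hbox{for some $z\in X$, $u\in V\cap B_X$ with }
\|z\|\le\|w-w'\|.
\]
\end{lemma}

\begin{proof}
Choose a convex symmetric weak$^*$ neighborhood $N$ of $0$ with
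$N\cap X\subset V$. By the Goldstine theorem there is $z\in X$ with
$\|z\|\le\|w-w'\|$ and $z\in w-w'+N$. The vector $u=(v-v'-z)/4$ has
norm at most $1$ and belongs to $\frac34N\cap X\subset V$.
\end{proof}

In the next two sections, $f$ denotes a map of a rooted tree into
$X$ satisfying
\begin{equation}\label{E:Bilip}
c\,d(x,y)\le\|f(x)-f(y)\|\le d(x,y)
\end{equation}
for some $c\in(0,1]$, and we put $\ep=c/20$. If $y\ne x$ is a
descendant of $x$, we call
\[
v(x,y)=\frac{f(y)-f(x)}{d(x,y)}\in B_X
\]
the {\it velocity} from $x$ to $y$.

\section{Countably branching trees do not embed into spaces with
small Szlenk indices}\label{S:Count}

\begin{proof}[Proof of Theorem \ref{T:Count}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{T:BKL}(a), and
(2)$\Rightarrow$(3) is obvious. Suppose that $\Sz(X)\le\omega$,
$\Sz(X^*)\le\omega$, and that $f:\cC_h\to X$ satisfies
\eqref{E:Bilip}. We show that $h$ is bounded in terms of $X$ and
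$c$.

By (S1), $X^*$ is separable. Applying (S2) to $X^*$, we get a dual
norm $|\cdot|$ on $X^{**}$. We normalize it so that
$\|\cdot\|\le|\cdot|\le A\|\cdot\|$. By scaling, there is $\delta>0$
with the following property.

\begin{itemize}
\item[$(**)$] If $0\le R\le A$ and $R-\delta<|w|\le R$, then $w$ has
a weak$^*$ neighborhood whose intersection with the ball
$\{|\cdot|\le R\}$ has diameter at most $\ep$.
\end{itemize}

(For $R\le\ep/2$ the whole ball has diameter at most $\ep$. For the
other $R$ we use (S2) with $\ep/A$.) Since $\Sz(X,\ep)$ is finite,
we can fix a number of moves $m$ as in Lemma \ref{L:Game} with
\begin{equation}\label{E:m}
m\ge\max\{A/(\ep\delta),\,2/\ep\}.
\end{equation}

For $R\in\mathbb{R}$ and $L\in\mathbb{N}$, let $P(R,L)$ be the
following statement. For every vertex $x$ at distance at most $h-L$
from the root, the weak$^*$ closure in $X^{**}$ of the set
\[
\{v(x,y):\ y\hbox{ is a descendant of }x,\ d(x,y)=L\}
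\]
contains a point $w$ with $|w|\le R$. Clearly $P(A,1)$ holds, and
$P(R,L)$ is false if $R<0$ and $L\le h$. Thus the next claim implies
that $h<(m+1)^j$, where $j$ is the least integer greater than
$A/(\ep\delta)$. This will complete the proof.

\begin{claim}\label{Cl:Step}
If $0\le R\le A$, then $P(R,L)$ implies $P(R-\ep\delta,(m+1)L)$.
\end{claim}

Assume $P(R,L)$. For each vertex $y$ at distance at most $h-L$ from
the root, choose an ultrafilter $\cU_y$ on the set of its
descendants at distance $L$, such that the weak$^*$ limit $w(y)$ of
$v(y,\cdot)$ along $\cU_y$ satisfies $|w(y)|\le R$.

Suppose that $P(R-\ep\delta,(m+1)L)$ fails at a vertex $x$. Below
each child of $x$ pick one vertex at distance $L$ from $x$ (the
child itself if $L=1$). Let $\cU$ be a free ultrafilter on the
infinite set of vertices picked.

We consider sequences $(x_0,\dots,x_m)$ in which $x_0$ is one of
these vertices and each $x_i$, $i\ge1$, is a descendant of $x_{i-1}$
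at distance $L$. Call a set of such sequences {\it large} if it
contains $(x_0,\dots,x_m)$ for $\cU$-almost all $x_0$, then for
$\cU_{x_0}$-almost all $x_1$, and so on. The large sets form an
ultrafilter. Taking weak$^*$ limits along it, put
\[
\bar w_0=\lim v(x,x_0),\qquad
\bar w_i=\lim v(x_{i-1},x_i)=\lim w(x_{i-1})\quad(1\le i\le m).
\]
Then $|\bar w_0|\le A$ and $|\bar w_i|\le R$ for $i\ge1$. The
average of $\bar w_0,\dots,\bar w_m$ is equal to $\lim v(x,x_m)$. By
the choice of $x$, its $|\cdot|$-norm exceeds $R-\ep\delta$.

Call $i\in\{1,\dots,m\}$ {\it good} if $|\bar w_i|>R-\delta$, and
let $k$ be the number of the remaining indices. Then
\[
R-\ep\delta<\frac{A+mR-k\delta}{m+1}\le R+\frac{A-k\delta}{m+1}.
\]
By \eqref{E:m}, this gives $k\le\ep(m+1)+A/\delta\le3\ep m$. For
each good $i$, let $W_i$ be a neighborhood of $\bar w_i$ given by
$(**)$. The set $S$ of all sequences with $w(x_{i-1})\in W_i$ for
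every good $i$ is large.

We now choose two sequences $(x_i)$ and $(x_i')$ in $S$
simultaneously. We keep their initial segments {\it extendable},
meaning that almost all continuations, in the iterated sense above,
belong to $S$. If $(x_0,\dots,x_{i-1})$ is extendable, then so is
$(x_0,\dots,x_i)$ for $\cU_{x_{i-1}}$-almost all $x_i$.

Since $\cU$ is free, we can start with two distinct extendable
vertices $x_0$ and $x_0'$. They lie below different children of $x$.
At step $i$, let $V_i$ be the neighborhood named by the $m$-move
strategy of Lemma \ref{L:Game}. Apply Lemma \ref{L:Couple} to
$w(x_{i-1})$, $w(x'_{i-1})$ and $V_i$. The velocities converge to
these points along $\cU_{x_{i-1}}$ and $\cU_{x'_{i-1}}$. So we can
choose $x_i$ and $x_i'$ which preserve extendability and satisfy
\[
v(x_{i-1},x_i)-v(x'_{i-1},x'_i)=z_i+4u_i,\qquad
\|z_i\|\le\|w(x_{i-1})-w(x'_{i-1})\|,
\]
with $u_i\in V_i\cap B_X$. We use $u_i$ as the answer of the second
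player.

Both sequences end up in $S$. Hence $\|z_i\|\le\ep$ for good $i$,
and $\|z_i\|\le2$ for the other $i$. The strategy gives
$\|\sum u_i\|\le2\ep m$. Therefore
\[
\frac{\|f(x_m)-f(x_m')\|}{L}\le2+(\ep m+2k)+8\ep m\le16\ep m<cm.
\]
On the other hand, $d(x_m,x_m')=2(m+1)L$. This contradicts
\eqref{E:Bilip} and proves the claim.
\end{proof}

\section{Weighted trees and separability of the
bidual}\label{S:Weighted}

For larger ordinals we replace the balls of the previous section by
general convex sets, from which we remove one slice at a time. The
rank of a vertex takes the place of the remaining height of the
tree.

\begin{proof}[Proof of Theorem \ref{T:Ord}]
Suppose first that $\Sz(Y)>\alpha$, where $Y=X$ or $Y=X^*$. Then
$s_\ep^\alpha(B_{Y^*})\ne\emptyset$ for some $\ep>0$. We apply
Proposition \ref{P:Emb} with $\Sigma=\cT_\alpha$ and
$K_\sigma=s_\ep^{\rk(\sigma)}(B_{Y^*})$ to the $\mathbb{R}$-tree
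obtained by turning the edges of $\cT_\alpha$ into segments. This
gives an embedding of $\cT_\alpha$ into $X$.
\medskip

Now suppose that $\Sz(X)\le\alpha$, $\Sz(X^*)\le\alpha$, and that
$f:\cT_\alpha\to X$ satisfies \eqref{E:Bilip}. By (S1), $X^*$ is
separable. Since $\omega^\alpha=\alpha$, the set of ordinals below
$\alpha$ contains $\omega$ and is closed under addition,
multiplication and exponentiation. By (S3), $\Dz(X^*)\le\alpha$.
Hence the ordinals
\[
\gamma_0=\omega^{\Sz(X,\ep)},\qquad\gamma=\gamma_0+1,\qquad
\Dz(X^*,\ep)
\]
are all smaller than $\alpha$.

For a vertex $x$, a rational $\ell>0$ and an ordinal $\xi$, let
$E(x,\ell,\xi)$ be the weak$^*$ closure in $X^{**}$ of the set
\[
\{v(x,y):\ y\hbox{ is a descendant of }x,\ d(x,y)=\ell,\
\rk(y)\ge\xi\}.
\]
For a weak$^*$ compact convex set $K\subset B_{X^{**}}$ and an
ordinal $\rho\ge1$, let $P(K,\rho)$ be the following statement:
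\[
E(x,\ell,\xi)\cap K\ne\emptyset\quad\hbox{for all $x,\ell,\xi$
such that }\rk(x)\ge\xi+\rho.
\]
Informally, from any vertex we can travel any distance with a
velocity weak$^*$ close to $K$, spending at most $\rho$ of the rank.
This statement has the following immediate properties.

\begin{itemize}
\item[{\bf (i)}] $P(B_{X^{**}},1)$ holds, and $P(K,\rho)$ implies
$P(K,\rho')$ for $\rho'\ge\rho$.

\item[{\bf (ii)}] If the sets $K_j$ decrease and $P(K_j,\rho_j)$
holds for each $j$, then $P(\bigcap K_j,\sup\rho_j)$ holds. This is
because $E(x,\ell,\xi)$ is compact.

\item[{\bf (iii)}] $P(\emptyset,\rho)$ is false for $\rho\le\alpha$,
as we see by taking $x$ to be the root and $\xi=0$.
\end{itemize}

\begin{claim}\label{Cl:Slice}
Suppose that $P(K,\rho)$ holds, $\varphi\in X^*$, and the slice
$K\cap\{\varphi>a\}$ is nonempty and has diameter at most $\ep$. Let
$b=\max_K\varphi$ and $t=b-a$. Then
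$P(K\cap\{\varphi\le b-\ep t\},\rho\gamma)$ holds.
\end{claim}

Suppose not. Then there are $x,\ell,\xi$ with
$\rk(x)\ge\xi+\rho\gamma$ such that $E=E(x,\ell,\xi)$ satisfies
$E\cap K\subset\{\varphi>b-\ep t\}$. By compactness there is a
closed convex symmetric weak$^*$ neighborhood $U$ of $0$ such that
\begin{equation}\label{E:U}
E\cap(K+U)\subset\{\varphi>b-\ep t\}\qquad\hbox{and}\qquad
|\varphi|\le\ep t\ \hbox{ on }U.
\end{equation}
Choose a rational $\kappa\in(0,\ep)$ with
$4\kappa B_{X^{**}}\subset U$.

We build two descending sequences of vertices $(x_i)$ and $(x_i')$,
following the strategy of Lemma \ref{L:Game} for the clock
$\gamma_0$. We maintain the inequalities
\[
\rk(x_i)\ge\xi+\rho\gamma_i,\qquad\rk(x_i')\ge\xi+\rho\gamma_i.
\]
Let $x_0$ and $x_0'$ be two distinct children of $x$, each at
distance $\kappa\ell$ from $x$ and of rank $\xi+\rho\gamma_0$. They
exist because $\xi+\rho\gamma_0<\rk(x)$.

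Suppose that in move $i$ the strategy names $\lambda_i$, $\gamma_i$
and $V_i$. Put $\ell_i=\lambda_i(1-\kappa)\ell$. Since
$\xi+\rho\gamma_{i-1}\ge(\xi+\rho\gamma_i)+\rho$, the statement
$P(K,\rho)$ provides points
\[
w_i\in K\cap E(x_{i-1},\ell_i,\xi+\rho\gamma_i),\qquad
w_i'\in K\cap E(x'_{i-1},\ell_i,\xi+\rho\gamma_i).
\]
By the definition of these sets and Lemma \ref{L:Couple}, we can
choose descendants $x_i$ of $x_{i-1}$ and $x_i'$ of $x'_{i-1}$, at
distance $\ell_i$ and of rank at least $\xi+\rho\gamma_i$, whose
velocities $v_i=v(x_{i-1},x_i)$ and $v_i'=v(x'_{i-1},x'_i)$ satisfy
\[
v_i-w_i\in\tfrac12U,\qquad v_i'-w_i'\in\tfrac12U,\qquad
v_i-v_i'=z_i+4u_i.
\]
Here $\|z_i\|\le\|w_i-w_i'\|$ and $u_i\in V_i\cap B_X$. We use $u_i$
as the answer of the second player.

The play ends after finitely many moves, at vertices $y$ and $y'$.
Both are at distance $\ell$ from $x$ and have rank at least $\xi$.
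So $v=v(x,y)$ and $v'=v(x,y')$ belong to $E$. Put
$w=\sum\lambda_iw_i\in K$. Then
\[
v-w=\sum\lambda_i(v_i-w_i)+\kappa\Big(v(x,x_0)-\sum\lambda_iv_i\Big)
\in\tfrac12U+\tfrac12U=U.
\]
By \eqref{E:U}, $\varphi(v)>b-\ep t$, and hence
$\varphi(w)>b-2\ep t$. Since $\varphi(w_i)\le b$ for all $i$, the
indices with $\varphi(w_i)\le a=b-t$ have total weight at most
$2\ep$. The same is true for $w_i'$.

Thus, outside a set of indices of total weight at most $4\ep$, both
$w_i$ and $w_i'$ belong to the given slice, and so $\|z_i\|\le\ep$.
It follows that $\sum\lambda_i\|z_i\|\le9\ep$. The strategy gives
$\|\sum\lambda_iu_i\|\le2\ep$. Therefore
\[
\|v-v'\|\le2\kappa+9\ep+8\ep<c.
\]
But $d(y,y')=2\ell$, so \eqref{E:Bilip} gives $\|v-v'\|\ge2c$. This
contradiction proves the claim.
\medskip

It remains to iterate the claim. Suppose that $P(K,\rho)$ holds and
that the slice $K\cap\{\varphi>a\}$ has diameter at most $\ep$. We
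apply the claim repeatedly with the same $\varphi$ and $a$, stopping
if the slice becomes empty. Each application multiplies
$\max\varphi-a$ by at most $1-\ep$, and removes no point with
$\varphi\le a$. By (i) and (ii) we get
\begin{equation}\label{E:OneSlice}
P(K\cap\{\varphi\le a\},\,\rho\gamma^\omega).
\end{equation}

Since $X^*$ is separable and $K$ is bounded, $K\setminus d_\ep(K)$
is a union of countably many slices of diameter at most $\ep$. We
remove them one after another using \eqref{E:OneSlice}. This is
possible because the trace of such a slice on a smaller convex set
is again a slice of diameter at most $\ep$. By (ii), we conclude
that $P(K,\rho)$ implies $P(d_\ep(K),\rho\gamma^{\omega^2})$.

Transfinite induction, with (ii) at limit stages, now gives
\[
P\big(d_\ep^{\,j}(B_{X^{**}}),\ \gamma^{\omega^2\cdot j}\big)
\qquad\hbox{for every ordinal }j.
\]
For $j=\Dz(X^*,\ep)$ the set is empty, while
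$\gamma^{\omega^2\cdot j}<\alpha$. This contradicts (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Bidual}]
(1)$\Rightarrow$(2). We may assume that $X$ is separable and
$X^{**}$ is not. Let $Y=X$ if $X^*$ is nonseparable, and $Y=X^*$
otherwise. Then $Y$ is separable and $Y^*$ is not. By (S1) there is
$\ep>0$ such that the sets $s_\ep^\beta(B_{Y^*})$ are never empty.
They eventually stabilize at a nonempty set $K$ with $s_\ep(K)=K$.

Proposition \ref{P:Emb} now applies to every countable rooted tree
$\Sigma$, with $K_\sigma=K$ for all $\sigma$. So each separable
$\mathbb{R}$-tree has a dense subset which embeds into $X$ with
distortion at most $2800/\ep^2$. The embedding extends to the whole
tree by continuity.\medskip

(2)$\Rightarrow$(3). The space $\cT$ is a subset of a separable
$\mathbb{R}$-tree.\medskip

(3)$\Rightarrow$(1). Let $X_0$ be the closed linear span of a
bilipschitz image of $\cT$. It is separable. Suppose that $X_0^{**}$
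is separable. Then $X_0^*$ is separable too, and by (S1) both
$\Sz(X_0)$ and $\Sz(X_0^*)$ are countable. Choose a countable
ordinal $\alpha$ which exceeds both of them and satisfies
$\omega^\alpha=\alpha$. Since $\cT_\alpha$ is isometric to a subset
of $\cT$, we get a contradiction with Theorem \ref{T:Ord}.
\end{proof}

\begin{remark}
Theorem \ref{T:Ord} also holds for $\alpha=\omega$. One direction
follows from Proposition \ref{P:Emb} as above. The other follows
from Theorem \ref{T:Count}, because $\cT_\omega$ contains every
$\cC_h$ isometrically.
\end{remark}

\section{Asymptotic cones and nonlinear quotients}\label{S:Appl}

\begin{proof}[Proof of Corollary \ref{C:Cones}]
(a) Every asymptotic cone of a non-elementary word hyperbolic group
is an $\mathbb{R}$-tree in which continuum many branches meet at
each point \cite{DP01}. We can therefore embed $\cT$ into it
isometrically, one vertex at a time, sending the children of each
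vertex into pairwise different unused branches. (The cone is
geodesically complete, so the branches contain segments of every
length.) Every separable subset of the cone lies in a separable
$\mathbb{R}$-tree. It remains to apply Theorem \ref{T:Bidual}.
\medskip

(b) Benjamini and Schramm \cite{BS97} proved that the Cayley graph
of a finitely generated nonamenable group $G$ admits a bilipschitz
embedding of the infinite binary tree. Hence it admits a
quasi-isometric embedding of the free group of rank $2$. This
induces a bilipschitz embedding of an asymptotic cone of the free
group into any given asymptotic cone of $G$. Separable subspaces of
reflexive spaces have separable biduals, so (a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Stab}]
(a) Suppose that $\max\{\Sz(X),\Sz(X^*)\}>\omega$. Then there is a
bilipschitz embedding $f:\cC_\infty\to X$. Multiplying $f$ by a
constant, we can make all distances between points of its image as
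large as we wish. By Theorem \ref{T:Count}, it suffices to derive
from this a bilipschitz embedding of $\cC_\infty$ into $Y$.

If $g:X\to Y$ is a quasi-isometric embedding, then $g\circ f$ is
such an embedding once these distances are large enough.

Let $q:Y\to X$ be a uniform quotient map. Subdividing segments, we
find $C\ge1$ with two properties. First,
$\|q(y)-q(y')\|\le C\|y-y'\|+C$ for all $y,y'\in Y$. Second, each
$x\in X$ with $\|x-q(y)\|\ge1$ has a preimage within distance
$C\|x-q(y)\|$ of $y$. Assume that all distances in the image of $f$
are at least $2C$.

Starting at the root and using the second property along each edge,
we construct a Lipschitz map $\widetilde f:\cC_\infty\to Y$ with
$q\circ\widetilde f=f$. The first property gives
\[
\|\widetilde f(x)-\widetilde f(x')\|\ge\frac{\|f(x)-f(x')\|}{2C},
\]
so $\widetilde f$ is bilipschitz.\medskip

(b) If $X^{**}$ is nonseparable, then Theorem \ref{T:Bidual} gives a
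bilipschitz embedding $f:\cT\to X$. For a Lipschitz quotient map
$q:Y\to X$, the lifting described above works for edges of all
lengths, and gives a Lipschitz map $\widetilde f:\cT\to Y$ with
$q\circ\widetilde f=f$. Since $q$ is Lipschitz, $\widetilde f$ is
bilipschitz. By Theorem \ref{T:Bidual}, $Y^{**}$ is nonseparable.
\end{proof}

\renewcommand{\refname}{\section{References}}

\end{document}
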